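\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Square Summability of the Spectral Gaps\\ of Non-Smooth Elliptic Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

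\begin{document}
\maketitle

\begin{abstract}
We show that the relative gaps in the spectrum of a divergence form operator with
bounded measurable coefficients are square summable, on every open set and in every
dimension, with a bound that depends only on the contrast of the coefficients. Similar
bounds hold on manifolds and for Maxwell's equations. In dimension one the exponent $2$
cannot be lowered. The main tool is the superharmonicity of a decay rate of the resolvent.
\end{abstract}

{\bf AMS-Classification:} 35P15, 35J15, 47A10, 58J50

\section{Introduction}

A gap in the spectrum of an elliptic operator is a range of frequencies at which the
underlying medium cannot vibrate. Composite media are built in order to have such gaps,
and their coefficients are discontinuous. It is therefore natural to ask how many wide
gaps a medium can have if one knows nothing but upper and lower bounds for its coefficients.

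Let $\Omega\subseteq\R^n$ be a non-empty open set. Let $A$ be a measurable function on
$\Omega$ with values in the real symmetric matrices, and let $\rho$ be measurable, with
\[
 0<a_-\le A(x)\le a_+,\qquad 0<\rho_-\le\rho(x)\le\rho_+ .
\]
We call $K:=a_+\rho_+/(a_-\rho_-)$ the \textit{contrast}. For $0\le V\in L^1_{loc}(\Omega)$ let
\begin{equation}\label{eq:L}
 L=\rho^{-1}\left(-\operatorname{div}A\nabla+V\right)
\end{equation}
be the Dirichlet realization in $L^2(\Omega,\rho\,dx)$. It is defined by the closure of the form
$Q(u):=\int_\Omega (A\nabla u\cdot\nabla\bar u+V|u|^2)\,dx$ on $C_0^\infty(\Omega)$.
A \textit{gap} is a bounded component $(\alpha,\beta)$ of $\R\setminus\sigma(L)$, and its
\textit{relative width} is $g:=\log(\beta/\alpha)\in(0,\infty]$. If the spectrum consists of eigenvalues
$\lambda_1\le\lambda_2\le\dots$, the relative widths are the non-zero numbers among
$g_k:=\log(\lambda_{k+1}/\lambda_k)$.

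For bounded $\Omega$ and $V=0$, Birman and Solomyak \cite{BS} proved Weyl's law without any
regularity of the coefficients. This gives $g_k\to0$. Remainder estimates, which give a rate,
require some regularity, see e.g.\ Zielinski \cite{Zi}. The universal inequalities going back
to Payne, P\'olya and Weinberger \cite{PPW}, see \cite{As} for a survey, bound each ratio
$\lambda_{k+1}/\lambda_k$ independently of the domain. Finer gap estimates for divergence form
operators, such as those in \cite{SMA}, involve derivatives of the coefficients. In the opposite
direction, Khrabustovskyi \cite{Kh} showed that any finite family of gaps can be prescribed
approximately by periodic media, if the contrast is allowed to be large.

Much more is known in dimension one. Marchenko and Ostrovskii \cite{MO} described the spectra of
periodic operators by a conformal map, the quasimomentum. Trace identities for this map lead to
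estimates for sums of squared gap lengths, see Kargaev and Korotyaev \cite{KK}, Korotyaev \cite{Ko}
for weighted operators, and Chelkak and Korotyaev \cite{CK} for matrix potentials. Without
periodicity, Bessonov and Denisov \cite{BD} proved a Szeg\H{o} theorem for strings, and Eichinger and
Luki\'c \cite{EL} proved universal thickness results for the spectra of half-line Schr\"odinger
operators. Related sum rules for transmission and scattering coefficients are derived from
causality in optics, see \cite{Ka,MM}. The spectral results just listed rest on transfer matrices. For $n\ge2$ and
measurable coefficients we know of no earlier summability result for the gaps, and of no
bound for the number of gaps of a given relative width in terms of the contrast. The aim of this
paper is to prove both.

The paper is organized as follows. Section \ref{sec:not} contains the notation and the minimum
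principle we use. In Section \ref{sec:decay} we introduce a decay rate of the resolvent, which takes
the place of the Lyapunov exponent. It is superharmonic in the frequency. Every gap forces it to be
large, while a single moving wave packet bounds it from above. Comparing the two effects gives our
main result, in which
\[
 \Psi(g):=\min\{g,g^2\}.
\]

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for all $n$, $\Omega$, $A$, $\rho$ and $V$ as above,
the relative widths $g_j$ of the gaps of $L$ satisfy
\[
 \sum_j\Psi(g_j)\le C\log(2K).
\]
In particular, for $0<g\le1$ at most $Cg^{-2}\log(2K)$ gaps have relative width $\ge g$. If the spectrum
is discrete, then $\sum_k\log^2(\lambda_{k+1}/\lambda_k)<\infty$.
\end{thm}

The next result covers closed manifolds and Neumann problems. Let $M$ be a connected manifold, not
necessarily compact or complete. Let it carry a measurable Riemannian metric and a probability
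measure $\mu$, such that in every chart the metric and the density of $\mu$ are locally bounded
from above and below. Let $L$ be the operator of the form $\int_M|\nabla u|^2d\mu$ on
$W^{1,2}(M,\mu)$, and assume that $\lambda_1:=\inf(\sigma(L)\setminus\{0\})>0$.

\begin{thm}\label{thm:manifold}
Let $X\in W^{1,2}(M,\mu)$ be real and non-constant with $|\nabla X|\le1$. Then the relative widths
$g_j$ of the gaps of $L$ contained in $(\lambda_1,\infty)$ satisfy, with an absolute constant $C$,
\[
 \sum_j\Psi(g_j)\le C\log\frac{2}{\lambda_1\Var_\mu(X)}.
\]
\end{thm}

No curvature assumption is made. Read in the other direction, the theorem says that the gaps improve the
concentration bound $\Var_\mu(X)\le1/\lambda_1$ by an exponential factor. Concentration estimates in terms
of a single eigenvalue are due to Gromov and Milman \cite{GM}, Chung, Grigor'yan and Yau \cite{CGY}, and
Gozlan and Herry \cite{GH}.

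On the whole space we obtain an explicit constant, also for systems. Let $P_1,\dots,P_n$ be Hermitian
$N\times N$ matrices with $P_1\ne0$. Let $\Ec$ be a measurable function on $\R^n$ with values in the
positive definite matrices, such that $\Ec$ and $\Ec^{-1}$ are bounded. The operator
$H:=-i\Ec^{-1}\sum_lP_l\partial_l$ with its maximal domain is self-adjoint in $L^2(\R^n;\C^N)$ with the
weight $\Ec$. Let $\bar\Ec$ be any limit of mean values of $\Ec$ over cubes whose side lengths tend to
infinity, and put
\[
 c_+:=\operatorname*{ess\,sup}_{x}\|\Ec(x)^{-1/2}P_1\Ec(x)^{-1/2}\|,\qquad
 \bar c:=\|\bar\Ec^{-1/2}P_1\bar\Ec^{-1/2}\|.
\]

\begin{thm}\label{thm:systems}
The gaps $(a_j,b_j)$ of $H$ satisfy $a_jb_j>0$ and
\[
 \sum_j\left(\frac{|a_j+b_j|}{2\sqrt{a_jb_j}}-1\right)\le\frac{c_+}{\bar c}-1 .
\]
\end{thm}

For example, take Maxwell's equations in $\R^3$ with permeability $1$ and a scalar permittivity
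$\rho\ge\rho_-$ of mean value $\bar\rho$, periodic or not. The spectrum is symmetric, so the gaps at positive
frequencies obey
\[
 \sum_j\frac{(\sqrt{b_j}-\sqrt{a_j})^2}{\sqrt{a_jb_j}}\le\sqrt{\bar\rho/\rho_-}-1 .
\]

These three theorems are proved in Section \ref{sec:proofs}. In Section \ref{sec:opt} we show that the
exponent $2$, the factor $\log K$ and the constant in Theorem \ref{thm:systems} cannot be improved in general,
and that the individual $g_k$ obey no rate. The examples are one-dimensional or thin. We do not know whether
the exponent $2$ in Theorem \ref{thm:main} is optimal for a fixed $n\ge2$.

\section{Notations and Superharmonic Functions}\label{sec:not}

All Hilbert spaces are complex. The letter $C$ denotes absolute constants unless stated otherwise, and
$\log_+x:=\max\{0,\log x\}$.

A function with values in $(-\infty,\infty]$ on an open subset of $\C$ is called \textit{superharmonic} if it
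is lower semicontinuous and its value at the centre of each closed disc in the set is at least its mean over the
boundary circle. We allow it to equal $+\infty$ on a whole component. With this convention increasing limits of
superharmonic functions are superharmonic. We need the following form of the minimum principle, see
\cite[Theorem 3.6.9]{Ra}.

\begin{lemma}\label{lem:min}
Let $U\subset\C$ be a domain whose boundary contains a line segment or a circle. Let $f$ be superharmonic and
bounded from below on $U$. If $\liminf_{z\to z_0}f(z)\ge0$ for every $z_0\in\partial U\cap\C$, then $f\ge0$ on $U$.
\end{lemma}

\section{The Decay Rate and its Properties}\label{sec:decay}

\begin{Def}
A pair $(D,B)$ of self-adjoint operators in a Hilbert space is \textit{admissible} if $\|B\|\le1$ and the
spectrum $E$ of $D+\xi B$ is the same for all $\xi\in\R$.
\end{Def}

In the applications $D+\xi B=e^{-i\xi X}De^{i\xi X}$ for a Lipschitz function $X$. Invertibility for complex $\xi$
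then means exponential decay of the resolvent, as in the method of Combes and Thomas \cite{CT}. We fix an
admissible pair for the whole section.

\subsection{Superharmonicity}

For $z,\xi\in\C$ let $d(z,\xi):=\|(D+\xi B-z)^{-1}\|^{-1}$ if the bounded inverse exists, and $d(z,\xi):=0$
otherwise. By a Neumann series, $|d(z,\xi)-d(z',\xi')|\le|z-z'|+|\xi-\xi'|$. Hence
\[
 d_*(z,\eta):=\inf\{d(z,\xi):|\Im\xi|\le\eta\},\qquad\eta\ge0,
\]
is $1$-Lipschitz in each variable and non-increasing in $\eta$. Admissibility gives $d_*(z,0)=\dist(z,E)$, and
taking adjoints gives $d_*(\bar z,\eta)=d_*(z,\eta)$.

\begin{Def}
For $\e>0$ let $\Omega_\e:=\{z\in\C:\dist(z,E)>\e\}$. The \textit{decay rate} is
\[
 r_\e(z):=\sup\{\eta\ge0:d_*(z,\eta)>\e\}\in(0,\infty],\qquad z\in\Omega_\e .
\]
\end{Def}

For $\eta\ge0$ we have $\eta<r_\e(z)$ if and only if $d_*(z,\eta)>\e$. Thus $r_\e$ is lower semicontinuous. It increases
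as $\e$ decreases, and
\begin{equation}\label{eq:basic}
 r_\e(\bar z)=r_\e(z),\qquad r_\e(z)\ge\dist(z,E)-\e\ge|\Im z|-\e .
\end{equation}
The next statement is of the same kind as Hartogs' theorem on radii of convergence and Vesentini's theorem on the
spectral radius \cite{Ve}. What matters for us is that the bound $1/\e$ for the resolvent is kept without any loss.

\begin{prop}\label{prop:super}
The function $r_\e$ is superharmonic on $\Omega_\e$.
\end{prop}

\begin{proof}
Let $U$ be a disc with $\overline U\subset\Omega_\e$. Let $F$ be a polynomial such that $h:=\Im F$ satisfies
$0<h<r_\e$ on $\partial U$. We claim that $h<r_\e$ on $U$. Note that $h>0$ on $\overline U$ and that
$\e':=\min_{\partial U}d_*(z,h(z))>\e$. Consider
\[
 I:=\{\theta\in[0,1]:d_*(z,\theta h(z))>\e\text{ for all }z\in\overline U\}.
\]
This set contains $0$ and is relatively open. Let $\theta\in I$, $s\in\R$ and $|t|\le\theta$. Then
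\[
 z\mapsto\big(D+(s+tF(z))B-z\big)^{-1}
\]
is holomorphic on $U$ and continuous on $\overline U$. Its norm is at most $1/\e'$ on $\partial U$, and hence on $\overline U$ by the
maximum principle. For fixed $z$ the numbers $s+tF(z)$ fill the strip $|\Im\xi|\le\theta h(z)$. Therefore
$d_*(z,\theta h(z))\ge\e'$ on $\overline U$ for every $\theta\in I$. So $I$ is also closed, and $1\in I$. This proves the claim.

Since $r_\e$ is positive and lower semicontinuous, its mean over $\partial U$ is the supremum of the means of the trigonometric
polynomials $h$ with $0<h<r_\e$ on $\partial U$. Each of them is of the form $\Im F$. The claim, evaluated at the centre of $U$,
now gives the mean value inequality.
\end{proof}

For real $t$ we have $t+i\e\in\Omega_\e$ exactly if $t\notin E$. We put $u_\e(t):=r_\e(t+i\e)$ for $t\notin E$ and $u_\e(t):=0$ for
$t\in E$.

\begin{cor}\label{cor:poisson}
For all $z$ with $\Im z>0$,
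\[
 r_\e(z+i\e)\ge\Im z\left(1+\frac1\pi\int_\R\frac{u_\e(t)}{|z-t|^2}\,dt\right).
\]
\end{cor}

\begin{proof}
Let $f$ be continuous and compactly supported with $0\le f\le u_\e$, and let $Pf$ be its Poisson integral. The function
$r_\e(z+i\e)-\Im z-Pf(z)$ is superharmonic in the upper half-plane, and it is bounded from below by \eqref{eq:basic}. Its lower
limit at $t\in\R$ is non-negative. For $t\notin E$ this follows from lower semicontinuity, and for $t\in E$ from \eqref{eq:basic} and
$f(t)=0$. By Lemma \ref{lem:min} the function is non-negative. Since $u_\e$ is lower semicontinuous, it is an increasing limit of such
functions $f$.
\end{proof}

\subsection{Wave Packets and Gaps}

The upper bound for the decay rate comes from one vector with small frequency and positive mean velocity.

\begin{lemma}\label{lem:test}
Let $w\in\dom D$ satisfy $\|w\|=1$, $\|Dw\|\le\delta$ and $\langle Bw,w\rangle\ge v>0$. If $\e,y>0$ and
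$0\le\eta<r_\e(i(\e+y))$, then
\[
 2(\e+y)(\eta v-y)\le(\delta+\eta)^2 .
\]
\end{lemma}

\begin{proof}
Let $\kappa:=\e+y$. We have $d(i\kappa,i\eta)>\e$ and $\Re\langle Dw,iw\rangle=0$. Hence
\begin{align*}
 \kappa^2-2\kappa y\le\e^2&\le\|Dw+i(\eta B-\kappa)w\|^2\\
 &=\|Dw\|^2+2\eta\Re\langle Dw,iBw\rangle+\|(\eta B-\kappa)w\|^2\\
 &\le\delta^2+2\eta\delta+\eta^2-2\kappa\eta v+\kappa^2 .\qedhere
\end{align*}
\end{proof}

\begin{thm}\label{thm:abstract}
Let $w$, $\delta>0$ and $v$ be as in Lemma \ref{lem:test}, and let $\omega>0$. Then every family of pairwise disjoint bounded intervals
$(a_j,b_j)\subset(\omega,\infty)\setminus E$ satisfies
\[
 \sum_j\left(\frac{b_j-a_j}{b_j+a_j}\right)^2\le C\log\frac{2(1+\delta/\omega)}{v}.
\]
\end{thm}

\begin{proof}
We may assume that the family is finite. Note that $v\le1$. We fix
\[
 \e:=4\delta/v,\qquad y:=\delta v/2\le\e/8 .
\]
For an interval $(a,b)$ of the family we write $m:=(a+b)/2$ and $R:=(b-a)/2$. We have to estimate the sum of the numbers $R^2/m^2$.

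\textit{Step 1: the upper bound.} The inequality of Lemma \ref{lem:test} fails for $\eta=\delta$, because its left side is then
$(\e+y)\delta v>4\delta^2$. Hence $r_\e(i(\e+y))\le\delta=2y/v$. Define the non-increasing function
\[
 S(\tau):=1+\frac1\pi\int_\tau^\infty\frac{u_\e(t)}{t^2}\,dt,\qquad\tau\ge\e .
\]
For $t\ge\e$ we have $t^2+y^2\le\frac{65}{64}t^2$. So Corollary \ref{cor:poisson} with $z=iy$ yields
\begin{equation}\label{eq:Supper}
 S(\e)\le3/v .
\end{equation}

\textit{Step 2: long intervals.} Let $R\ge20\e$ and $R':=0.9R$. The closed disc $|z-m|\le R'$ lies in $\Omega_\e$. Let $z$ be on its boundary with
$\Im z>\e$. Then $|z-i\e-m|\le R$, and therefore $|z-i\e-t|\le R+t-m\le t$ for all $t\ge b$. Corollary \ref{cor:poisson} gives
$r_\e(z)\ge S(b)(\Im z-\e)$. By symmetry and positivity of $r_\e$,
\[
 r_\e(z)\ge S(b)\,(|\Im z|-\e)\qquad\text{on the whole circle }|z-m|=R'.
\]
On this circle $|\Im z|\ge(\Im z)^2/R'=\big(R'^2-\Re[(z-m)^2]\big)/(2R')$, and the last expression is harmonic. By Proposition
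\ref{prop:super} and the minimum principle,
\[
 r_\e(z)\ge S(b)\left(\frac{R'^2-\Re[(z-m)^2]}{2R'}-\e\right)\qquad\text{for }|z-m|\le R'.
\]
We take $z=t+i\e$ with $|t-m|\le R/2$ and obtain
\[
 u_\e(t)\ge S(b)\left(\frac{0.81-0.25}{1.8}-0.05\right)R\ge\frac{S(b)R}4 .
\]
Since $m-R/2\ge R/2\ge\e$ and $\int_{m-R/2}^{m+R/2}t^{-2}dt\ge R/m^2$, it follows that
\[
 S(m-R/2)\ge S(b)\left(1+\frac{R^2}{4\pi m^2}\right).
\]
The intervals are disjoint and $S\ge1$ is non-increasing. Applying this inequality to the long intervals from right to left, we find that
the product of the factors $1+R^2/(4\pi m^2)$ is at most $S(\e)$. Now $\log(1+x/(4\pi))\ge x/14$ for $0\le x\le1$. By \eqref{eq:Supper} the long
intervals contribute at most $14\log(3/v)$ to the sum.

\textit{Step 3: short intervals.} Let $R<20\e$. For $t\in(a,b)$ we have $t\le2m$, hence $R/m\le\min\{1,40\e/t\}$. Moreover
$2R/m\le\log(b/a)$. Thus
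\[
 \frac{R^2}{m^2}\le\frac12\int_a^b\min\left\{1,\frac{40\e}t\right\}\frac{dt}t .
\]
The intervals are disjoint subsets of $(\omega,\infty)$. So the short ones contribute at most
$\frac12+\frac12\log_+(40\e/\omega)$. Since $40\e=160\delta/v$, the theorem follows.
\end{proof}

If the frequency of the wave packet can be made arbitrarily small, no constant is lost. The comparison function
$\sqrt{(t-a)(b-t)}$ below is the usual lower bound for the Lyapunov exponent in a gap, see \cite{KK,CK}. It also appears in the
Combes--Thomas estimate of \cite{BCH}.

\begin{thm}\label{thm:sharp}
Let $w_l\in\dom D$ be unit vectors with $\|Dw_l\|\to0$ and $\langle Bw_l,w_l\rangle\to v>0$. Then the bounded components $(a_j,b_j)$ of
$\R\setminus E$ satisfy $a_jb_j>0$ and
\[
 \sum_j\left(\frac{|a_j+b_j|}{2\sqrt{a_jb_j}}-1\right)\le\frac1v-1 .
\]
\end{thm}

\begin{proof}
By passing to the limit, the inequality of Lemma \ref{lem:test} holds with $\delta=0$. Fix $\e>0$ and $\theta>1/v$. For $\eta=\theta y$ and small $y>0$ this
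inequality fails. Hence $r_\e(i(\e+y))\le\theta y$ for small $y$. We insert this into Corollary \ref{cor:poisson} and let first $y\to0$ and then
$\theta\to1/v$. This gives
\[
 \frac1\pi\int_\R\frac{u_\e(t)}{t^2}\,dt\le\frac1v-1 .
\]
The function $\gamma:=\lim_{\e\to0}r_\e$ is superharmonic on $\C\setminus E$, and $\gamma(z)\ge|\Im z|$. Let $t\in\R\setminus E$ and $\e_1<\dist(t,E)$. By monotonicity
and lower semicontinuity,
$\liminf_{\e\to0}u_\e(t)\ge\liminf_{\e\to0}r_{\e_1}(t+i\e)\ge r_{\e_1}(t)$.
Letting $\e_1\to0$ and using Fatou's lemma we get
\begin{equation}\label{eq:sumrule}
 \frac1\pi\int_{\R\setminus E}\frac{\gamma(t)}{t^2}\,dt\le\frac1v-1 .
\end{equation}
Let $(a,b)$ be a gap and $U:=\C\setminus\big((-\infty,a]\cup[b,\infty)\big)$. With the principal branch of the root,
$h(z):=\Re\sqrt{(z-a)(b-z)}$ is harmonic on $U$ and tends to $0$ on $\partial U$. Moreover $h(z)\le|\Im z|+(b-a)/2$. So Lemma \ref{lem:min} applies to
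$\gamma-h$, and $\gamma(t)\ge\sqrt{(t-a)(b-t)}$ on $(a,b)$. We have $0\in E$, and by \eqref{eq:sumrule} the point $0$ is not an endpoint of the gap. Hence $ab>0$. It
remains to use
\[
 \frac1\pi\int_a^b\frac{\sqrt{(t-a)(b-t)}}{t^2}\,dt=\frac{|a+b|}{2\sqrt{ab}}-1 .\qedhere
\]
\end{proof}

\section{Square Summability of the Spectral Gaps}\label{sec:proofs}

We first translate Theorem \ref{thm:abstract} to operators of second order.

\begin{prop}\label{prop:second}
Let $T$ be a closed, densely defined operator from $\Hc_0$ to $\Hc_1$, and let $L:=T^*T$. Let $G:\Hc_0\to\Hc_1$ be bounded with $\|G\|\le c$. Assume
that for every $\xi\in\R$ there are unitary operators $U_\xi$ on $\Hc_0$ and $W_\xi$ on $\Hc_1$ with $W_\xi^{-1}TU_\xi=T+\xi G$. Let $u\in\dom T$ and
$p\in\dom T^*$ be unit vectors with
\[
 \|Tu\|\le\delta,\qquad\|T^*p\|\le\delta,\qquad\Re\langle Gu,p\rangle\ge cv,
\]
where $c,\delta,v>0$. Then for every $\lambda>0$ and all pairwise disjoint bounded intervals $(\alpha_j,\beta_j)\subset(\lambda,\infty)\setminus\sigma(L)$,
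\[
 \sum_j\Psi\big(\log(\beta_j/\alpha_j)\big)\le C\log\frac{2(1+\delta/\sqrt\lambda)}{v}.
\]
\end{prop}

\begin{proof}
On $\Hc_0\oplus\Hc_1$ put
\[
 D:=\begin{pmatrix}0&T^*\\T&0\end{pmatrix},\qquad B:=\frac1c\begin{pmatrix}0&G^*\\G&0\end{pmatrix}.
\]
Conjugation by $U_\xi\oplus W_\xi$ turns $D$ into $D+c\xi B$, so the pair is admissible. The unit vector $w:=(u,p)/\sqrt2$ satisfies $\|Dw\|\le\delta$ and
$\langle Bw,w\rangle\ge v$. We have $D^2=T^*T\oplus TT^*$, and the spectra of the two summands agree outside $0$. Hence $t\notin\sigma(D)$ whenever $t>0$ and
$t^2\notin\sigma(L)$.

Let $(\alpha,\beta)$ be one of the intervals, $g:=\log(\beta/\alpha)$ and $q:=\lceil g\rceil$. Split $(\sqrt\alpha,\sqrt\beta)$ into $q$ intervals $(a,b)$ with
$\log(b/a)=g/(2q)$. Each of them has $(b-a)/(b+a)=\tanh(g/(4q))\ge g/(5q)$. The squares of these $q$ quotients add up to at least
$g^2/(25q)\ge\Psi(g)/50$. Now apply Theorem \ref{thm:abstract} with $\omega=\sqrt\lambda$ to all these pieces.
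\end{proof}

The three theorems of the introduction now follow by choosing suitable wave packets.

\begin{proof}[Proof of Theorem \ref{thm:systems}]
Choose $\mathbf w\in\C^N$ and a sign such that $\pm P_1\mathbf w\cdot\bar{\mathbf w}=\bar c\;\bar\Ec\mathbf w\cdot\bar{\mathbf w}>0$. Put $D:=H$ and
$B:=\pm c_+^{-1}\Ec^{-1}P_1$. Then $B$ is self-adjoint in the weighted space and $\|B\|\le1$. Since
$e^{-i\xi x_1}He^{i\xi x_1}=H\pm c_+\xi B$, the pair is admissible.

Let $Q_l$ be the cubes defining $\bar\Ec$, with side lengths $\ell_l\to\infty$. Choose Lipschitz functions $0\le\chi_l\le1$ which equal $1$ on $Q_l$, vanish at
distance $\ge\ell_l^{1/2}$ from $Q_l$ and satisfy $|\nabla\chi_l|\le\ell_l^{-1/2}$. The vectors $w_l:=\chi_l\mathbf w/\|\chi_l\mathbf w\|$ satisfy $\|Hw_l\|\to0$ and
$\langle Bw_l,w_l\rangle\to\bar c/c_+$. The assertion follows from Theorem \ref{thm:sharp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
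Let $\Hc_0:=L^2(M,\mu)$, and let $\Hc_1$ be the space of square integrable complex vector fields. Put $T:=-i\nabla$ on $W^{1,2}(M,\mu)$ and $Gu:=u\nabla X$. Let
$U_\xi$ and $W_\xi$ be the multiplication by $e^{i\xi X}$. Then the assumptions of Proposition \ref{prop:second} on $T$ and $G$ hold with $c=1$.

We may assume $\int X\,d\mu=0$, and we write $s^2:=\Var_\mu(X)$. The kernel of $L$ consists of the constants. So there is an $f\in\dom L$ of mean zero with $Lf=X$, and
\[
 \nu^2:=\|\nabla f\|^2=\langle X,f\rangle\le s^2/\lambda_1 .
\]
Take $u:=1$ and $p:=\nabla f/\nu$. Then $Tu=0$ and $\|T^*p\|=s/\nu=:\delta$. Moreover
\[
 v:=\langle Gu,p\rangle=\frac1\nu\int_M\nabla X\cdot\nabla f\,d\mu=\frac{s^2}\nu\ge s\sqrt{\lambda_1}.
\]
In particular $\lambda_1s^2\le1$. Since $\delta/v=1/s$, we get $(1+\delta/\sqrt{\lambda_1})/v\le2/(s\sqrt{\lambda_1})$. Proposition \ref{prop:second} with $\lambda=\lambda_1$
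gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Hc_0:=L^2(\Omega,\rho\,dx)$ and $\Hc_1:=L^2(\Omega;\C^n)\oplus L^2(\Omega)$. Define
\[
 Tu:=(-iA^{1/2}\nabla u,\,V^{1/2}u),\qquad Gu:=(uA^{1/2}e_1,\,0),
\]
where $\dom T$ is the form domain of $L$. Then $L=T^*T$ and $\|G\|\le c:=(a_+/\rho_-)^{1/2}$. For $U_\xi$ and $W_\xi$ we take the multiplication by $e^{i\xi x_1}$.

Let $\lambda>0$ with $\lambda\ge\inf\sigma(L)$. Choose $u\in C_0^\infty(\Omega)$ with $\int\rho|u|^2dx=1$ and $Q(u)\le2\lambda$. We write $\|\cdot\|_2$ for the unweighted norm, so
that $\|u\|_2^2\ge1/\rho_+$. Put
\[
 p:=\nu^{-1}(uA^{-1/2}e_1,\,0),\qquad\nu:=\|uA^{-1/2}e_1\|_2 .
\]
Then $\|p\|=1$ and $\|u\|_2^2/a_+\le\nu^2\le\|u\|_2^2/a_-$. Therefore
\[
 \langle Gu,p\rangle=\frac{\|u\|_2^2}{\nu}\ge\left(\frac{a_-}{\rho_+}\right)^{1/2}=cK^{-1/2}.
\]
For $\phi\in\dom T$ the matrices $A^{1/2}$ and $A^{-1/2}$ cancel in $\langle T\phi,p\rangle=-i\nu^{-1}\int\partial_1\phi\,\bar u\,dx$. Hence $p\in\dom T^*$ and
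$T^*p=-i(\nu\rho)^{-1}\partial_1u$, although $A$ is only measurable. It follows that
\[
 \|T^*p\|^2\le\frac{\|\partial_1u\|_2^2}{\nu^2\rho_-}\le\frac{2\lambda}{a_-}\cdot\frac{a_+\rho_+}{\rho_-}=2K\lambda .
\]
So Proposition \ref{prop:second} applies with $v=K^{-1/2}$ and $\delta=(2K\lambda)^{1/2}$. For the parts of the gaps lying in $(\lambda,\infty)$ it gives the bound
\[
 C\log\big(2\sqrt K(1+\sqrt{2K})\big)\le C\log(5K),
\]
which does not depend on $\lambda$. If $\inf\sigma(L)>0$, we take $\lambda=\inf\sigma(L)$. Otherwise we let $\lambda\to0$.
\end{proof}

\section{Optimality of the Estimates}\label{sec:opt}

In this section we consider strings, that is, the operator \eqref{eq:L} with $\Omega=(0,1)$ and $V=0$.

\begin{thm}\label{thm:example}
Let $K>1$, and let $(\theta_k)$ be a sequence of positive numbers tending to $0$. There is a string of contrast $K$, made of two materials, such that the numbers
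$g_k=\log(\lambda_{k+1}/\lambda_k)$, $k\ge1$, satisfy
\[
 \sum_kg_k^p=\infty\quad\text{for all }1\le p<2,\qquad\limsup_{k\to\infty}g_k/\theta_k=\infty .
\]
This holds both for Dirichlet and for Neumann boundary conditions.
\end{thm}

\begin{proof}
Choose $\tau\in(0,1)$ with $K=(1+\tau)^2/(1-\tau)^2$. We take $\rho=1+\tau s$ and $1/A=1-\tau s$ with a function $s:(0,1)\to\{\pm1\}$.

\textit{Step 1: the construction.} Let $L_j:=8+\lfloor j\log^2j\rfloor$ for $j\ge1$. Then $\sum1/L_j<\infty$, and $\sum L_j^{1-p}=\infty$ for $p<2$. Let $s_j$ be the
$1$-periodic function which on $[0,1)$ equals $-1$ if $|x-\frac12|<1/(2L_j)$ and $1$ otherwise. Below we choose positive integers $N_j$ inductively, such that $N_{j+1}$ is a multiple of
$2L_jN_j$. Put
\[
 \sigma_0:=1,\qquad\sigma_j(x):=\prod_{i\le j}s_i(N_ix),\qquad m_j:=\prod_{i>j}(1-2/L_i)\in[m_0,1),
\]
where $m_0>0$. By the Borel--Cantelli lemma $\sigma_j$ converges almost everywhere. Its limit is $s$. The function $\sigma_j$ is constant on the intervals of the grid
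$(2L_jN_j)^{-1}\Z$. So on each interval of the grid $N_{j+1}^{-1}\Z$ the mean value of $s$ is $m_j\sigma_j$. Whatever the later choices are, we therefore have
\begin{equation}\label{eq:weak}
 \left|\int_0^x(s-m_j\sigma_j)\,dx'\right|\le\frac2{N_{j+1}},\qquad0\le x\le1 .
\end{equation}
For $\omega>0$ let $Y(x,\omega)$ solve
\[
 Y'=\omega\begin{pmatrix}0&1/A\\-\rho&0\end{pmatrix}Y,\qquad Y(0)=I .
\]
Then $\omega^2$ is a Dirichlet or Neumann eigenvalue exactly if an off-diagonal entry of $Y(1,\omega)$ vanishes. Let $Y_j$ be the corresponding solution with $s$ replaced by
$m_j\sigma_j$. It depends only on $N_1,\dots,N_j$. Integrating $(Y_j^{-1}Y)'$ by parts and using \eqref{eq:weak}, we obtain
\begin{equation}\label{eq:approx}
 Y(1,\omega)-Y_j(1,\omega)=O(1/N_{j+1}),
\end{equation}
uniformly for bounded $\omega$ and uniformly in the later choices.

\textit{Step 2: one cell.} Write $\tau m_j=\tanh\zeta$ and $\nu_j:=(1-\tau^2m_j^2)^{1/2}$. The number $\zeta$ stays in a compact subset of $(0,\infty)$ as $j$ varies. The coefficients
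belonging to $Y_j$ are $\rho=\nu_je^{\zeta\sigma_j}$ and $1/A=\nu_je^{-\zeta\sigma_j}$. Put
\[
 \varphi:=\omega\nu_j/N_j,\qquad\varphi_2:=\varphi/L_j,\qquad\varphi_1:=\varphi-\varphi_2,\qquad
 R_\pm(\psi):=\begin{pmatrix}\cos\psi&e^{\mp\zeta}\sin\psi\\-e^{\pm\zeta}\sin\psi&\cos\psi\end{pmatrix}.
\]
Across an interval of the grid $N_j^{-1}\Z$ on which $\sigma_{j-1}=\pm1$, the transfer matrix is
$T_\pm:=R_\pm(\varphi_1/2)R_\mp(\varphi_2)R_\pm(\varphi_1/2)$. Multiplying out gives
\[
 T_+=\begin{pmatrix}\Delta&t_{12}\\t_{21}&\Delta\end{pmatrix},\qquad
 T_-=\begin{pmatrix}\Delta&-t_{21}\\-t_{12}&\Delta\end{pmatrix},
\]
where
\begin{align}
 \Delta&=\cos\varphi-2\sinh^2\zeta\,\sin\varphi_1\sin\varphi_2,&
 \Gamma&:=\sin\varphi+2\sinh^2\zeta\,\cos\varphi_1\sin\varphi_2,\label{eq:disc}\\
 t_{12}&=e^{-\zeta}(\sinh2\zeta\,\sin\varphi_2+\Gamma),&
 t_{21}&=e^{\zeta}(\sinh2\zeta\,\sin\varphi_2-\Gamma).\notag
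\end{align}
Let $\varphi=\pi\ell$ with an integer $\ell\in[L_j/4,3L_j/4]$. Then $\sin\varphi_2\ge2^{-1/2}$, and $q:=(-1)^\ell\cos\varphi_2$ satisfies $|q|\le2^{-1/2}$. We obtain
\begin{align*}
 t_{12}&=2\sinh\zeta\,\sin\varphi_2\;e^{-\zeta}(\cosh\zeta+q\sinh\zeta),\\
 t_{21}&=2\sinh\zeta\,\sin\varphi_2\;e^{\zeta}(\cosh\zeta-q\sinh\zeta).
\end{align*}
Since $0<e^{-\zeta}(\cosh\zeta+q\sinh\zeta)<1<e^{\zeta}(\cosh\zeta-q\sinh\zeta)$, compactness shows that $t_{12}$ and $t_{21}-t_{12}$ have a positive lower bound independent of $j$ and
$\ell$. Their derivatives in $\varphi$ are uniformly bounded. So there is a $t_0\in(0,1)$, depending only on $\tau$, such that $0<t_{12}<t_{21}$ on the compact set
\[
 F_j:=\{\varphi:|\varphi-\pi\ell|\le t_0\text{ for some integer }\ell\in[L_j/4,3L_j/4]\}.
\]

\textit{Step 3: many cells.} Let $\varphi\in F_j$. Both matrices $T_\pm$ have determinant $1$ and the real eigenvalues $\Delta\pm\sqrt{t_{12}t_{21}}$. Let $\Lambda$ be the one with
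$|\Lambda|>1$. The eigenlines of $T_+$ have the slopes $\pm\sqrt{t_{21}/t_{12}}$, and those of $T_-$ have the slopes $\pm\sqrt{t_{12}/t_{21}}$. These four lines are distinct, and none of them is a
coordinate axis. Uniformly on $F_j$, the matrices $\Lambda^{-l}T_\pm^l$ converge as $l\to\infty$ to projections $\Pi_\pm$ of rank one, whose ranges and kernels are these four lines. Consequently every
non-empty product of factors $\Pi_\pm$ has non-zero off-diagonal entries.

Let $N_1,\dots,N_{j-1}$ be fixed. Put $J:=2L_{j-1}N_{j-1}$, and $J:=1$ if $j=1$. Then $Y_j(1,\omega)$ is a product of $J$ factors $T_\pm^{N_j/J}$, with signs that do not depend on $N_j$. Hence
$\Lambda^{-N_j}Y_j(1,\omega)$ converges, uniformly for $\varphi\in F_j$, to a product of factors $\Pi_\pm$ as $N_j\to\infty$. So for large $N_j$ the off-diagonal entries of $Y_j(1,\omega)$ do not vanish for
$\varphi\in F_j$. By \eqref{eq:approx} the same is true for $Y(1,\omega)$, provided that $N_{j+1}$ is large enough. Each $N_j$ only has to exceed bounds that depend on its predecessors, so the inductive choice
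is possible.

\textit{Step 4: counting the gaps.} We have shown that the intervals
\[
 I_{j,\ell}:=\{\omega^2:\omega>0,\ |\omega\nu_j/N_j-\pi\ell|\le t_0\},\qquad\ell\in\Z\cap[L_j/4,3L_j/4],
\]
contain no eigenvalue. By the min-max principle $\lambda_k\le\pi^2k^2a_+/\rho_-$. If the $N_j$ grow fast enough, the intervals are therefore pairwise disjoint and lie above $\lambda_1$. For each $j$ there are at
least $L_j/4$ of them, and each has relative width
\[
 2\log\frac{\pi\ell+t_0}{\pi\ell-t_0}\ge\frac{t_0}{L_j}.
\]
Since $g\mapsto g^p$ is superadditive for $p\ge1$, we get $\sum_kg_k^p\ge\frac14t_0^p\sum_jL_j^{1-p}=\infty$ for $1\le p<2$.

Finally, if $I_{j,\ell}\subset(\lambda_k,\lambda_{k+1})$, then $g_k\ge t_0/L_j$, and $k\ge c_\tau N_j$ with a constant $c_\tau>0$. We may take $N_j$ so large that $\theta_k\le1/(jL_j)$ for all $k\ge c_\tau N_j$. Then
$g_k/\theta_k\ge jt_0$.
\end{proof}

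\begin{rem}
The exponent $2$ in Theorem \ref{thm:manifold} cannot be lowered in any dimension. Consider the Neumann problem on $(0,1)\times(0,h)^{n-1}$ with the coefficients $A(x_1)I$ and $\rho(x_1)$ of Theorem
\ref{thm:example}. Below a constant multiple of $h^{-2}$ its eigenvalues are those of the string. With $X$ a fixed small multiple of $x_1$, the number $\lambda_1\Var_\mu(X)$ does not depend on $h$ for small $h$.
But for $1\le p<2$ the sum of the numbers $\min\{g_k,g_k^p\}$ tends to infinity as $h\to0$.
\end{rem}

\begin{rem}
The growth $\log K$ in Theorem \ref{thm:main} is attained. Let $A=1$. Let $\rho=K$ on the interval of length $K^{-1/2}$ centred at $\frac12$, and $\rho=1$ elsewhere. A tent function shows that
$\lambda_1\le CK^{-1/2}$. If $u(\frac12)=0$, then $|u(x)|^2\le|x-\frac12|\int_0^1|u'|^2$, and hence $\int_0^1\rho|u|^2\le\frac12\int_0^1|u'|^2$. Thus $\lambda_2\ge2$ and $g_1\ge\frac12\log K-C$.
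\end{rem}

\begin{rem}
The right side in Theorem \ref{thm:systems} cannot be multiplied by a constant less than $1$. Take $n=1$, $P_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\Ec=\operatorname{diag}(Z,1/Z)$, where $Z$ is
$1$-periodic and equals $e^{\zeta}$ and $e^{-\zeta}$ on the two halves of the period. Then $c_+/\bar c-1=\cosh\zeta-1\sim\zeta^2/2$ as $\zeta\to0$. By \eqref{eq:disc} with $\varphi_1=\varphi_2=\omega/2$, the discriminant is
$1-2\cosh^2\zeta\,\sin^2(\omega/2)$. So the gaps are centred at the points $\pi\ell$ with $\ell\in\Z$ odd, and they have the half-width $R=2\arcsin(\tanh\zeta)\sim2\zeta$. The left side of the inequality is at least
$\sum_{\ell\text{ odd}}R^2/(2\pi^2\ell^2)=R^2/8\sim\zeta^2/2$.
\end{rem}

\end{document}
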